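# Manin–Mumford for motives over curves, and Zilber–Pink modulo p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weight filtration of a non-semisimple Nori motivic local system on a complex curve splits at only finitely many points, unless the extension data come from an elliptic scheme or from $\mathbb G_m$. This gives a relative Manin–Mumford theorem for one-parameter families of algebraic cycles of any codimension. For example, a general pencil of plane quartics has only finitely many members with torsion Ceresa cycle. The main step holds over a base of any dimension: the motivically unlikely points are not Zariski dense modulo $p$.

## 1. Introduction

### 1.1. The problem

Let $X$ be a smooth connected complex variety of dimension $d$, and let $M$ be a Nori motivic local system on $X$. We suppress perverse shifts, so that $M$ has the weights of its stalks $M_x$.

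Terenzi [Te] studies two loci. The exceptional locus is where the motivic Galois group of $M_x$ drops. The *weight-splitting locus* $\mathrm{WL}(M)$ is where $M_x$ is the sum of its weight-graded pieces. He proves that both are countable unions of algebraic subvarieties, with the expected fields of definition. The Zilber–Pink philosophy [Pi, Kl, BKU] predicts much more: the overdetermined part of these loci should not be Zariski dense.

Let $\mathfrak g\subset \mathrm{End}(M)$ be the Lie algebra of the motivic Galois group of $M$. It is itself a motivic local system. Let $\mathfrak g(x)\subset\mathfrak g_x$ be the Lie algebra of the motivic Galois group of $M_x$. Put
$$Q(x)=\mathfrak g_x/\mathfrak g(x),\qquad c(x)=\dim Q(x)_{\mathbb C}/F^0 ,$$
where $F$ is the Hodge filtration. The integer $c(x)$ counts the conditions that the extra structure at $x$ imposes on the periods.

**Definition.** A point $x$ is *unlikely* if $c(x)>d$ or $F^{-1}Q(x)_{\mathbb C}\ne Q(x)_{\mathbb C}$.

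In the second case the conditions are dependent, by Griffiths transversality.

### 1.2. Previous results

For sections of abelian schemes, finiteness of unlikely torsion specializations is the relative Manin–Mumford problem. After work of Raynaud [Ra], Masser–Zannier [MZ] and Corvaja–Masser–Zannier [CMZ], it was solved by Gao–Habegger [GH]. Recent preprints treat Zilber–Pink in abelian varieties [OA] and for curves in $Y(1)^3$ [Pa]. All of these results lie within mixed Shimura varieties.

For general cycles, the intermediate Jacobian is not algebraic and much less was known.

- Gao–Zhang [GZ], Hain [Ha2] and Kerr–Tayou [KT] control positive-dimensional components of torsion loci. Finiteness for the isolated points is stated as an expectation in [KT, §3].
- Finiteness of points of *bounded degree* is known for the Ceresa cycle on an open subset of $\mathcal M_g$ [GZ], and over curves when the monodromy Lie algebra is perfect [CT].
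- Finiteness for some special families of Ceresa cycles is proved in [BDDS], by reduction to sections of abelian schemes.

Modulo $p$, Dogra [Do] and Dogra–Pandit [DP] show that the unlikely points on a curve in $\mathbb G_m^3$ or in an abelian variety have finitely many reductions. The latter paper gives explicit bounds.

### 1.3. New results

Let $\mathfrak n=W_{-1}\mathfrak g$ be the Lie algebra of the unipotent radical of the motivic Galois group. It is zero exactly when $M$ is semisimple.

**Theorem A.** *Let $X$ be a curve, and suppose $M$ is not semisimple. Then only finitely many points of $\mathrm{WL}(M)$ are unlikely. Consequently $\mathrm{WL}(M)$ is finite, unless $\mathfrak n$ has rank two and Hodge type $\{(-1,0),(0,-1)\}$, or rank one and Hodge type $(-1,-1)$.*

Both exceptions are necessary. They occur for a non-torsion section of a non-isotrivial elliptic scheme, and for the Kummer motive of a non-constant unit.

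**Corollary B.** *Let $X$ be a smooth connected complex curve.*

1. *Let $f:Y\to X$ be smooth and projective. Let $Z$ be a cycle of codimension $c$ on $Y$, homologically trivial on the fibres, whose normal function $\nu_Z$ is not torsion. Suppose $Z_x$ is torsion in $\mathrm{CH}^c(Y_x)$ for infinitely many $x\in X(\mathbb C)$. Then a nonzero multiple of $\nu_Z$ takes values in the elliptic scheme attached to a rank two subvariation of $R^{2c-1}f_*\mathbb Q(c)$ of type $\{(-1,0),(0,-1)\}$.*
2. *Consider a smooth projective family of curves of genus $g\geq3$ over $X$, with Zariski dense monodromy in $\mathrm{Sp}_{2g}$ and non-torsion Ceresa normal function. Then only finitely many fibres have torsion Ceresa cycle in the Chow group. This applies to a general pencil of plane quartics.*

Here the Ceresa cycle is formed using a degree one divisor class $e$ with $(2g-2)e$ canonical.

Now let $d$ be arbitrary, and let $k\subset\mathbb C$ be a finitely generated field of definition for $X$ and $M$. Let $\mathcal X$ be a model of $X$ over a finitely generated ring $R_0$ with fraction field $k$. Let $\lambda:R_0\hookrightarrow \mathrm W(\mathbb F_q)$ be an embedding into a ring of Witt vectors, with $q$ a power of $p$. Such embeddings exist for infinitely many $p$ [Ca]. If $k$ is a number field, all but finitely many of its primes give one.

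We say that $x\in X(\bar k)$ *has a reduction in* $U\subset\mathcal X_{\bar{\mathbb F}_p}$ if, for some extension $\bar k\to\bar{\mathbb Q}_p$ of $\lambda$, the point $x$ is integral and reduces into $U$.

**Theorem C.** *There is a smooth model $\mathcal X/R_0$ with geometrically connected fibres having the following property. For every embedding $\lambda$, there is a dense open $U_\lambda\subset\mathcal X_{\bar{\mathbb F}_p}$ in which no unlikely point of $X(\bar k)$ has a reduction.*

There is no restriction on the degree or ramification of the points, and no ordinarity hypothesis.

**Corollary D.**

1. *Let $X\subset\mathcal A_g$ be a geometrically irreducible subvariety over a number field, and let $S$ be the smallest special subvariety containing it. Consider the points of $X(\bar{\mathbb Q})$ lying on special subvarieties of $S$ of codimension greater than $\dim X$. At all but finitely many primes, their reductions are not Zariski dense in the reduction of $X$.*
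2. *Suppose $M$ is semisimple, and each $\mathbb Q$-simple ideal of its monodromy Lie algebra has $F^3\neq0$. Then $\mathfrak g(x)=\mathfrak g_x$ for every $x$ having a reduction in $U_\lambda$.*

Part (1) is the modulo $p$ form of Pink's conjecture for $\mathcal A_g$. Part (2) applies to smooth hypersurfaces of dimension $n\ge3$ and degree at least $n+2$. For them, one Zariski open condition modulo one prime forces the motivic Galois group to have maximal dimension.

We do not prove the full Zilber–Pink conjecture in characteristic zero. Also, Corollary B concerns torsion of the cycle itself. The locus where only its complex Abel–Jacobi class is torsion is conjecturally controlled in the same way, but is not treated here.

### 1.4. Method

The entries of the Sen operators of a crystalline local system are functions on an infinite cover of an affinoid. We show that, outside a proper closed subset of the special fibre, each $\mathbb Q_p$-linear combination of their minors vanishes either everywhere or nowhere. A small Galois group at one point therefore forces an identity on the whole cover. Differentiating that identity gives Theorem C. On a curve, Theorem C at two primes bounds the denominators of all the splittings.

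Bounding residue discs first is the strategy of Raynaud, Coleman and Buium, as explained and extended in [Do, DP]. Bounding torsion orders by reduction at two primes is classical. The operators go back to Sen [Se]; see [He] for the relative theory. Lemma 2.1 is an analogue of a result on $F$-isocrystals in [DvH, §3.2]. The use of period maps in Proposition 3.3 follows an idea of Lawrence–Venkatesh [LV].

## 2. A non-vanishing lemma

Let $O_K=\mathrm W(\bar{\mathbb F}_p)$ and $K=O_K[1/p]$, and let $\mathbb C_p$ be the completion of $\bar K$. Normalize valuations by $\mathrm{val}(p)=1$.

Let $R$ be the $p$-adic completion of an étale $O_K[T_1^{\pm1},\dots,T_d^{\pm1}]$-algebra, with $R/p$ a domain. It is a regular domain, with a Frobenius lift $\varphi$ satisfying $\varphi(T_i)=T_i^p$. Inside an algebraic closure of $\mathrm{Frac}\,R$, let $\bar R$ be the union of the finite normal $R$-algebras that are étale after inverting $p$. Put
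$$\Pi=\mathrm{Gal}(\bar R/R),\qquad \mathcal R=\widehat{\bar R}[1/p].$$
A *point* is an $O_K$-algebra map $\xi:\bar R\to O_{\bar K}$. It extends to a map $\mathcal R\to\mathbb C_p$, written $f\mapsto f(\xi)$.

Let $L$ be the completion of $\mathrm{Frac}\,R$ for the $p$-adic valuation. Fix an $R$-embedding $j:\bar R\to O_{\bar L}$. It induces a map $G_L=\mathrm{Gal}(\bar L/L)\to\Pi$ and a continuous $G_L$-equivariant map $j:\mathcal R\to\widehat{\bar L}$. The latter need not be injective.

We use the following facts from Brinon's theory [Br2, Ch. 6, 8]. Let $B$ be the relative crystalline period ring with connection. For a crystalline representation $V$ of $\Pi$, the module $D(V)=(V\otimes B)^\Pi$ is projective over $R[1/p]$ and is an $F$-isocrystal on $R/p$. It has a Griffiths transverse filtration with projective graded pieces, and
$$V\otimes B=D(V)\otimes B,\qquad V=\mathrm{Fil}^0(D(V)\otimes B)^{\varphi=1,\nabla=0}.\tag{1}$$
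Crystalline representations are stable under subquotients and tensor operations, and $D$ is an exact tensor functor. The same theory holds over $L$ [Br1], compatibly with $j$.

Call $V$ *good* if it is crystalline and $D(V)$ has constant Newton polygon. Sums, tensor products, duals, exterior powers and Tate twists of good representations are good.

**Lemma 2.1.** *If $V$ is good, every $G_L$-stable subspace of $V$ is $\Pi$-stable.*

*Proof.* Let $R^{\rm ur}\subset\bar R$ be the union of the finite étale $R$-subalgebras. Let $S\subset B$ be its $p$-adic completion. Let $O'$ be the completion of the maximal unramified extension of $O_L$, so that $j$ gives $S\subset O'$. We first show that $D=D(V)$ satisfies
$$(D\otimes_R S)^{\varphi=1}=(D\otimes_R O')^{\varphi=1}.\tag{2}$$

Let $P_1\subset P_2$ be the perfections of $S/p\subset O'/p$. The Frobenius lifts give compatible $\varphi$-equivariant embeddings $S\subset \mathrm W(P_1)$ and $O'\subset \mathrm W(P_2)$. The domain $S/p$ is normal, and $O'/p$ is separable over its fraction field. Hence $P_1\cap (O'/p)=S/p$. By successive approximation, $\mathrm W(P_1)\cap O'=S$. Since $D$ is projective, it suffices to show that $(D\otimes \mathrm W(P_i))^{\varphi=1}$ is the same for $i=1,2$.

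As its Newton polygon is constant, $D$ has a filtration with isoclinic quotients of distinct slopes. A quotient of slope $b/a$ has a lattice on which $p^{-b}\varphi^a$ linearizes to an isomorphism. The slope zero quotient $D_0$ has a $\varphi$-invariant basis over $S[1/p]$. These are results of Katz and Crew; see [Ke, §§3–4].

Over $\mathrm W(P_i)$, either $\varphi$ or $\varphi^{-1}$ is topologically nilpotent on each quotient of nonzero slope. So $\varphi-1$ is bijective there. The invariants of $D\otimes \mathrm W(P_i)$ are thus canonically those of $D_0\otimes \mathrm W(P_i)$. For both values of $i$, these form the $\mathbb Q_p$-span of the invariant basis. This proves (2).

By taking an exterior power, it suffices to prove the lemma for a $G_L$-stable line $V_1\subset V$. Let $D_1\subset D\otimes L$ be its crystalline module. After a Tate twist, the filtration of $D_1$ jumps at $0$. By weak admissibility, $D_1$ has slope zero. So $D_1\otimes O'$ is generated by a $\varphi$-invariant horizontal vector $w$, which lies in $\mathrm{Fil}^0$.

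By (2), $w$ belongs to $D\otimes S$. It is horizontal and lies in $\mathrm{Fil}^0$ there, since both properties can be checked over $O'$. By (1), $w$ is an element of $V$, and it is fixed by $I=\mathrm{Gal}(\bar R/R^{\rm ur})$. Base change to $L$ shows that $w$ spans $V_1$.

Finally, $G_L\to\Pi/I=\pi_1(\mathrm{Spec}\,R/p)$ is surjective, because $R/p$ is normal. Hence $V_1$ is $\Pi$-stable. ∎

**Lemma 2.2.** *Let $V$ be good, and let $\alpha:V\to\mathcal R$ be $\mathbb Q_p$-linear and $\Pi$-equivariant. There is $a\in R\smallsetminus pR$ such that $f(\xi)\ne0$ for every nonzero $f\in\alpha(V)$ and every point $\xi$ at which $a(\xi)$ is a unit.*

*Proof.* As $\gamma$ runs through $\Pi$, the valuations $\mathrm{val}\circ j\circ\gamma$ run through all extensions to $\bar R$ of the $p$-adic valuation of $R$. By normality, $g\in\bar R$ is divisible by $p^m$ as soon as all $j(\gamma g)$ are. Passing to the limit, an element $f\in\mathcal R$ is zero as soon as all $j(\gamma f)$ are zero.

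The kernel of $j\alpha$ is $G_L$-stable, hence $\Pi$-stable by Lemma 2.1. It therefore equals $\ker\alpha$. Thus $j$ is injective on $\alpha(V)$.

The set
$$\mathcal F=\alpha(V)\cap\big(\widehat{\bar R}\smallsetminus p\widehat{\bar R}\big)$$
is compact and $\Pi$-stable, and it meets every line in $\alpha(V)$. By compactness there is an integer $n$ with $\mathrm{val}\,j(f)\le n$ for all $f\in\mathcal F$.

The image of $\mathcal F$ in $\bar R/p^{n+1}$ is finite. Choose representatives $g_1,\dots,g_m$ in a finite normal $R$-algebra $R'\subset\bar R$. By $\Pi$-stability, each $g_i$ has valuation at most $n$ at every height one prime of $R'$ above $p$. So $p^n/g_i\in R'\otimes_RR_{(p)}$. Choose $a\in R\smallsetminus pR$ with $ap^n\in g_iR'$ for all $i$.

If $a(\xi)$ is a unit, then $\mathrm{val}\,g_i(\xi)\le n$ for all $i$. Every $f\in\mathcal F$ is congruent to some $g_i$ modulo $p^{n+1}$, so $f(\xi)\neq0$. ∎

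## 3. Galois groups in general residue discs

For a de Rham representation $E$ of the Galois group of a finite extension of $K$, put $h^i(E)=\dim\mathrm{gr}^iD_{\rm dR}(E)$. Thus $h^{-1}(\mathbb Q_p(1))=1$. These numbers are additive in exact sequences of de Rham representations.

Let $\mathcal X$ be a smooth separated $O_K$-scheme of finite type and relative dimension $d$, with nonempty geometrically connected fibres. Let $\mathbb L$ be a lisse $\mathbb Q_p$-sheaf on $\mathcal X_K$ such that:

- **(i)** $\mathbb L$ is crystalline on the generic fibre of the $p$-adic completion of $\mathcal X$;
- **(ii)** $\mathbb L$ has a finite filtration whose graded pieces are subquotients of sums of sheaves $R^ng_*\mathbb Q_p(m)$, with $g$ smooth and projective over $\mathcal X_K$.

Let $\mathbf A$ be the Zariski closure of the image of $\pi_1(\mathcal X_K)$, with Lie algebra $\mathfrak a$. For $x\in\mathcal X(\bar K)$, let $\mathfrak m(x)\subset\mathfrak a_x$ be the Lie algebra of the Zariski closure of the image of $\mathrm{Gal}(\bar K/K(x))$.

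**Theorem 3.1.** *There is a dense open $U\subset\mathcal X_{\bar{\mathbb F}_p}$ such that every $x\in\mathcal X(O_{\bar K})$ reducing into $U$ satisfies*
$$h^i(\mathfrak a_x/\mathfrak m(x))=0\quad(i\le-2),\qquad h^{-1}(\mathfrak a_x/\mathfrak m(x))\le d.$$

Choose an open $\mathrm{Spf}\,R$ in the completion of $\mathcal X$, with $R$ as in §2. Newton polygons are constant on a dense open set [Ke, §3]. So we may assume that the representation $V$ of $\Pi$ given by $\mathbb L$ is good. Let $\mathbf H\subset\mathbf A$ be the Zariski closure of the image of $\Pi$, with Lie algebra $\mathfrak h$.

A point $\xi$ above $x$ gives a map $\mathrm{Gal}(\bar K/K(x))\to\Pi$, and hence inclusions $\mathfrak m(x)\subset\mathfrak h\subset\mathfrak a$. By additivity, the theorem follows from the next two propositions.

**Proposition 3.2.** *There is $a\in R\smallsetminus pR$ such that, whenever $a(\xi)$ is a unit,*
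$$h^i(\mathfrak h/\mathfrak m(x))=0\quad (i\ne0,-1),\qquad h^{-1}(\mathfrak h/\mathfrak m(x))\le d.$$

*Proof.* **Step 1: the Sen operators.** Let $t$ be Fontaine's period of $\mathbb Q_p(1)$. The degree zero graded piece of the relative de Rham period ring is the polynomial ring $\mathcal R[y_1,\dots,y_d]$, where $y_l=t^{-1}\log(T_l/[T_l^\flat])$ [Br2, Ch. 5]. The operator $t\nabla_{T_l\partial/\partial T_l}$ acts on it as $\partial/\partial y_l$. If $\chi$ is the cyclotomic character and $\kappa_l$ is the Kummer cocycle of $T_l$, then
$$\gamma y_l=\chi(\gamma)^{-1}\big(y_l-\kappa_l(\gamma)\big).$$

The graded comparison isomorphism [Br2, Ch. 8] is a $\Pi$-equivariant isomorphism
$$\iota:V\otimes\mathcal R[y]\xrightarrow{\ \sim\ }\bigoplus_i\mathrm{gr}^iD(V)\otimes\mathcal R[y]\,t^{-i}.$$
On the target, let $\mu$ act as multiplication by $i$ on the $i$-th summand. Let $\vartheta_l$ be $t$ times the map $\mathrm{gr}^iD(V)\to\mathrm{gr}^{i-1}D(V)$ induced by $\nabla_{T_l\partial/\partial T_l}$. The $\vartheta_l$ commute with each other, and $[\mu,\vartheta_l]=-\vartheta_l$.

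Elements of $V$ are horizontal, so $\partial\iota/\partial y_l=-\vartheta_l\iota$. It follows that $\theta_l=\iota^{-1}\vartheta_l\iota$ is independent of $y$, and that $\partial(\iota^{-1}\mu\iota)/\partial y_l=\theta_l$. Therefore
$$\iota^{-1}\mu\iota=\theta_0+\sum_{l=1}^dy_l\theta_l,\qquad \theta_0,\dots,\theta_d\in\mathrm{End}(V)\otimes\mathcal R.\tag{3}$$
For $l\geq1$ we have $\gamma\theta_l=\chi(\gamma)\theta_l$. Since (3) is $\Pi$-invariant, we also have $\gamma\theta_0=\theta_0+\sum_l\kappa_l(\gamma)\theta_l$.

Let $\mathcal K$ be the Kummer extension of $\mathbb Q_p$ by $\mathbb Q_p(1)^d$ attached to $(T_1,\dots,T_d)$, with its usual basis $e_0,\dots,e_d$. It is good, because the $T_l$ are units. The formulas above say that $e_l\mapsto\theta_l$ defines a $\Pi$-equivariant map
$$s:\mathcal K\to\mathrm{End}(V)\otimes\mathcal R.$$
The minors of $s$ define a $\Pi$-equivariant map
$$\alpha:\bigoplus_r\Lambda^r\mathcal K\otimes\Lambda^r\mathrm{End}(V)^\vee\to\mathcal R,$$
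whose source is good. Let $a$ be given by Lemma 2.2 for this map.

**Step 2: specialization.** Fix $\xi$ with $a(\xi)$ a unit, and write $\mathfrak m=\mathfrak m(x)$. The point $\xi$ induces a filtered, $\mathrm{Gal}(\bar K/K(x))$-equivariant map from the relative de Rham period ring to $B_{\rm dR}$. On graded pieces it sends $y_l$ to some $c_l\in\mathbb C_p$. It specializes $\iota$ to the Hodge–Tate decomposition at $x$. Hence
$$\sigma=\theta_0(\xi)+\sum_{l=1}^d c_l\theta_l(\xi)$$
is the grading operator of that decomposition.

The Hodge–Tate cocharacter factors through the Zariski closure of the Galois image [Se]. So $\sigma\in\mathfrak m_{\mathbb C_p}$. The space
$$\Theta=\sum_{l=1}^d\mathbb C_p\,\theta_l(\xi)$$
has dimension at most $d$, and $\mathrm{ad}\,\sigma$ acts on it by $-1$.

**Step 3: propagation and differentiation.** Let $\pi:\mathrm{End}(V)\to\mathrm{End}(V)/\mathfrak m$ be the quotient map, and let $r$ be the rank of $\pi\circ s(\xi)$ on $\mathcal K_{\mathbb C_p}$.

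Since $\mathfrak m$ is defined over $\mathbb Q_p$, the $(r+1)$-minors of $\pi\circ s$ in $\mathbb Q_p$-bases lie in the image of $\alpha$. They vanish at $\xi$, so they are zero in $\mathcal R$ by Lemma 2.2. Equivalently,
$$\Lambda^{r+1}\mathcal K\otimes\Lambda^{r+1}\mathfrak m^\perp\subset\ker\alpha.$$
The subspace $\ker\alpha$ is $\Pi$-stable, and $\Pi$ is Zariski dense in $\mathbf H$. Consequently
$$\mathrm{rank}\big(\pi\circ\mathrm{Ad}(h)\circ s(\xi)\big)\le r\qquad\text{for all }h\in\mathbf H(\mathbb C_p).\tag{4}$$

At a matrix $P$ of rank $r$, a tangent vector to the variety of matrices of rank at most $r$ maps $\ker P$ into $\mathrm{im}\,P$. Apply this to (4) at $h=1$. The vector $e_0+\sum c_le_l$ lies in the kernel of $\pi\circ s(\xi)$, and the image of this map is $\pi(\Theta)$. We obtain
$$[\mathfrak h_{\mathbb C_p},\sigma]\subset\mathfrak m_{\mathbb C_p}+\Theta.$$
The left side is the sum of the eigenspaces of $\mathrm{ad}\,\sigma$ on $\mathfrak h_{\mathbb C_p}$ with nonzero eigenvalue. The number $h^i(\mathfrak h/\mathfrak m)$ is the multiplicity of the eigenvalue $i$ on $(\mathfrak h/\mathfrak m)_{\mathbb C_p}$. The proposition follows. ∎

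**Proposition 3.3.** *At every point, $h^i(\mathfrak a/\mathfrak h)=0$ for all $i<0$.*

*Proof.* The representation $\mathfrak a/\mathfrak h$ of $\Pi$ is crystalline, so these numbers do not depend on the point. We compute them at a $K$-point $x_0$ of $\mathrm{Spec}\,R[1/p]$.

We use two results. First, a local system on a connected smooth variety that is de Rham at one classical point is de Rham everywhere. On de Rham local systems, the relative functor $D_{\rm dR}$ is an exact tensor functor to filtered vector bundles with connection, compatible with pullback [LZ, Thm. 3.9]. Second, on $\mathcal X_K$ it comes from a tensor functor $D^{\rm alg}$ to regular algebraic connections with algebraic filtrations, and
$$\dim_KH^0_{\rm dR}(\mathcal X_K,D^{\rm alg}\mathbb E)=\dim_{\mathbb Q_p}H^0(\mathcal X_{\bar K},\mathbb E)\tag{5}$$
for every de Rham local system $\mathbb E$ [DLLZ, Thm. 1.1].

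Let $\mathbf A^{\rm geo}\subset\mathbf A$ be the geometric monodromy group. Since $\Pi$ surjects onto $\mathrm{Gal}(\bar K/K)$, we have $\mathbf A=\mathbf H\mathbf A^{\rm geo}$. Let $\omega$ be the fibre functor given by $D_{\rm dR}$ at $x_0$. It yields $K$-forms $\mathbf A_\omega$, $\mathbf H_\omega$, $\mathbf A^{\rm geo}_\omega$ of these groups inside $\mathrm{GL}(\omega(\mathbb L))$. Let $\mathbf D\subset\mathbf A_\omega$ be the differential Galois group of $D^{\rm alg}\mathbb L$ at $x_0$.

**Step 1: $\mathbf A_\omega^{\rm geo}\subset\mathbf D$.** For $g$ smooth and projective, $D^{\rm alg}(R^ng_*\mathbb Q_p)$ is the Gauss–Manin connection ([Sc, Thm. 8.8] and [DLLZ, §4.1]). By regularity and [De1, 4.2.9], its differential Galois group has semisimple identity component. By (ii), $\mathbf D^\circ$ is therefore an extension of a semisimple group by a unipotent group. So every character of $\mathbf D$ has finite order.

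Let $\mathbb E$ be a tensor construction on $\mathbb L$. Its geometrically constant part has trivial connection, so
$$\omega(\mathbb E)^{\mathbf A^{\rm geo}_\omega}\subset\omega(\mathbb E)^{\mathbf D}.$$
By (5), this is an equality.

By Chevalley's theorem, $\mathbf D$ is the stabilizer of a line in some $\omega(\mathbb E)$. A positive tensor power of that line is fixed pointwise by $\mathbf D$, hence by $\mathbf A_\omega^{\rm geo}$. So $\mathbf A^{\rm geo}_\omega$ stabilizes the line, as required.

**Step 2: the period map.** Let $\widehat O$ be the completed local ring of $\mathcal X_K$ at $x_0$. The horizontal trivialization over $\widehat O$ turns the Hodge filtration into a map from $\mathrm{Spec}\,\widehat O$ to a flag variety of $\omega(\mathbb L)$. Let $F_0$ be the image of the closed point, and let $\Sigma$ be the Zariski closure of the image.

We have $\mathbf DF_0\subset\Sigma$. Indeed, the algebraic filtration defines a $\mathbf D$-equivariant morphism from the principal $\mathbf D$-bundle of the connection to the flag variety. The formal horizontal section is Zariski dense in that bundle, by Picard–Vessiot theory.

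We also have $\Sigma\subset\overline{\mathbf H_\omega F_0}$. To see this, apply $D_{\rm dR}$ to all representations of $\mathbf H$, viewed as local systems on the affinoid of $R[1/p]$. Horizontal trivialization gives an exact tensor filtration on $\omega\otimes\widehat O$. Such a filtration is split by a cocharacter of $\mathbf H_\omega$ over $\widehat O$ [Zi]. Over this complete local ring, a cocharacter is conjugate to its reduction. So the period map factors through $\mathbf H_\omega F_0$.

Combining the two steps,
$$\mathbf A_\omega F_0=\mathbf H_\omega\mathbf A_\omega^{\rm geo}F_0\subset\overline{\mathbf H_\omega F_0}.$$
The orbits of $F_0$ under $\mathbf A_\omega$ and $\mathbf H_\omega$ thus have the same dimension. Their dimensions are $\sum_{i<0}h^i(\mathfrak a)$ and $\sum_{i<0}h^i(\mathfrak h)$. This proves the proposition and Theorem 3.1. ∎

## 4. Proof of Theorem C and Corollary D

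We return to the notation of §1 and use the following known facts.

**(M1)** Motivic local systems have realizations in admissible variations of mixed Hodge structure and in lisse $\ell$-adic sheaves. These are compatible with the Betti realization, tensor operations, weights and stalks. An object is semisimple exactly when its weight filtration splits. Base change from $\bar k$ to $\mathbb C$ is fully faithful, with image stable under subquotients. Objects and morphisms over $\bar k$ descend to finite extensions of $k$. See [IM], [Tu] and [Te, §§1, 2, 4].

**(M2)** Let $G_x$ be the motivic Galois group of $M$ at the base point $x$, and let $G(x)$ be that of $M_x$. The algebraic monodromy group $G_x^{\rm geo}$ is normal in $G_x$, and $G_x=G^{\rm geo}_xG(x)$. See [Jac] and [Te, §1.3].

**(M3)** The $p$-adic realization of a Nori motive over a $p$-adic field is de Rham, and its $D_{\rm dR}$ is the filtered de Rham realization [DN, §4]. In particular, the numbers $h^i$ are the dimensions of the graded pieces of the Hodge filtration.

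**Lemma 4.1.** *After shrinking $X_k$, the object $M$ is a subquotient of a finite sum of objects $R^nf_*\mathbb Q(m)$, where each $f$ is the complement of a relative strict normal crossings divisor in a smooth projective $X_k$-scheme.*

*Proof.* By [Te, §2], we may work with motives over the function field and then spread out. Every such motive is a subquotient of a sum of motives $H^n(Y,Z)(m)$, with $Y$ smooth and $Z=Z_1\cup\dots\cup Z_r$ a strict normal crossings divisor ([HMS, Ch. 9] and resolution of singularities).

Let $s_i$ be the canonical section of $\mathcal O(Z_i)$. Let $\pi_i:Y_i\to Y$ be defined by $u_iv_i=s_i$ in the total space of $\mathcal O(Z_i)\oplus\mathcal O$. This map has the section $(s_i,1)$ and is a trivial $\mathbb G_m$-bundle away from $Z_i$. Small polydiscs centred on $Z_i$ have contractible preimage. Hence
$$R\pi_{i*}\mathbb Q=\mathbb Q\oplus j_{i!}\mathbb Q(-1)[-1],$$
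where $j_i$ is the inclusion of $Y\smallsetminus Z_i$.

The $Z_i$ are transverse, so $Y'=Y_1\times_Y\dots\times_YY_r$ is smooth and the Künneth formula applies. It shows that $H^n(Y,Z)(-r)$ is a summand of $H^{n+r}(Y')$. We may take $Y$, and hence $Y'$, quasi-projective. A good compactification of $Y'$ finishes the proof. ∎

Shrinking $X$ does not change the motivic Galois group [Te, §2], and is harmless for our theorems. Choose $R_0$ and a smooth model $\mathcal X$ with geometrically connected fibres, over which the families of Lemma 4.1 and their compactifications extend. If $X$ is a curve, arrange also that $\mathcal X$ is the complement of a finite étale divisor in a smooth proper curve $\bar{\mathcal X}$.

The sheaves $R^nf_*\mathbb Z(m)$ induce a lattice $\Lambda$ in the Betti realization of $M$. For every $\ell$, the lattice $\Lambda\otimes\mathbb Z_\ell$ comes from a lisse sheaf on $\mathcal X[1/\ell]$. Its weight-graded pieces are pure of the corresponding weights [De2].

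**Proof of Theorem C.** Base change along $\lambda:R_0\to \mathrm W(\mathbb F_q)\subset O_K$, and let $\mathbb L$ be the $p$-adic realization of $M$.

The cohomology of the complement of a relative normal crossings divisor in a smooth proper scheme is crystalline [Fa, §V]. So $\mathbb L$ is crystalline at every classical point of the generic fibre of the completion of $\mathcal X$. A local system with this property is crystalline [GY, Thm. 1.1]. This gives (i). The weight spectral sequence of the compactification gives (ii). Let $U_\lambda$ be the open set of Theorem 3.1.

Suppose $x$ has a reduction in $U_\lambda$, and use the corresponding embedding $\bar k\to\bar K$. By (M1), motivic subobjects of tensor constructions are stable under open subgroups of the relevant Galois groups. Therefore
$$\mathrm{Lie}(G_x^{\rm geo})\otimes\mathbb Q_p\subset\mathfrak a_x\subset\mathfrak g_x\otimes\mathbb Q_p,\qquad\mathfrak m(x)\subset\mathfrak g(x)\otimes\mathbb Q_p.$$
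By (M2), the map $\mathfrak a_x/\mathfrak m(x)\to Q(x)\otimes\mathbb Q_p$ is surjective. It is equivariant for an open subgroup of $\mathrm{Gal}(\bar K/K(x))$.

Theorem 3.1 and (M3) now give $\mathrm{gr}_F^iQ(x)=0$ for $i\le-2$ and $\dim\mathrm{gr}_F^{-1}Q(x)\le d$. So $x$ is not unlikely. ∎

**Proof of Corollary D.** (1) Add a level structure, pass to the smooth locus, and let $M$ be the $H_1$ of the universal abelian scheme. The motivic Galois group of an abelian variety is its Mumford–Tate group [An, Thm. 1.2.1]. At a very general point, $\mathfrak g(x)=\mathfrak g_x$ by [Te, §3]. So $\mathfrak g$ is the generic Mumford–Tate Lie algebra. Thus $c(x)$ is the codimension in $S$ of the smallest special subvariety through $x$. Apply Theorem C.

(2) The argument is a form of the level three argument of [BKU]. Suppose $x$ is not unlikely. By semisimplicity, write $\mathfrak g_x=\mathfrak g(x)\oplus\mathfrak q$ as a motive. It is pure of weight zero, so $\mathfrak q$ has Hodge types $(i,-i)$ with $|i|\le1$.

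The kernel $\mathfrak z$ of the adjoint action of $\mathfrak g(x)$ on $\mathfrak q$ is an ideal of $\mathfrak g_x$. For degree reasons, $\mathfrak z_{\mathbb C}$ contains $F^3\mathfrak g_{x,\mathbb C}$. So $\mathfrak z$ meets each simple ideal of $\mathrm{Lie}(G_x^{\rm geo})$ non-trivially, and hence contains it. By (M2), $\mathfrak q=0$. ∎

## 5. Proof of Theorem A and Corollary B

Let $X$ be a curve and suppose $M$ is not semisimple. By [Te, §4], $\mathrm{WL}(M)\subset X(\bar k)$.

For $x\in\mathrm{WL}(M)$, let $s_x:\mathrm{gr}^WM_x\to M_x$ be the unique motivic splitting. Let $n(x)$ be the least positive integer such that
$$n(x)\,s_x(\mathrm{gr}^W\Lambda_x)\subset\Lambda_x.$$
Fix an embedding $\lambda$ and an extension $\bar k\to\bar{\mathbb Q}_p$. Every point of $X(\bar k)$ then has a reduction in $\bar{\mathcal X}(\bar{\mathbb F}_p)$, possibly on the boundary.

**Lemma 5.1.** *For $x\in\mathrm{WL}(M)$, the prime-to-$p$ part of $n(x)$ depends only on the reduction $z$ of $x$.*

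*Proof.* Enlarge $\mathbb F_q$ so that $z$ is rational. The completed local ring at $z$ is $\mathrm W(\mathbb F_q)[[u]]$. If $z$ is on the boundary, choose $u$ to be an equation for the boundary. Let $\Gamma$ be the fundamental group of the spectrum of this ring, with the boundary removed.

If $z$ is interior, then $\Gamma=\mathrm{Gal}(\bar{\mathbb F}_q/\mathbb F_q)$. Otherwise, by Abhyankar's lemma, the covers are generated by roots of unity and roots of $u$ of order prime to $p$. In that case $\Gamma$ is the tame Galois group of $\mathbb F_q((u))$.

In both cases, the local Galois group of a point $x$ reducing to $z$ has open image in $\Gamma$. At the boundary, this holds because $0<\mathrm{val}\,u(x)<\infty$.

Let $\ell\ne p$. For $j<i$, the $\ell$-adic sheaf $\mathrm{Hom}(\mathrm{gr}^W_iM,\mathrm{gr}^W_jM)$ is pure of weight $j-i<0$ on the special fibre. No open subgroup of $\Gamma$ fixes a nonzero vector in it. This is clear for interior $z$. At the boundary, the vectors fixed by an open subgroup of inertia have Frobenius weights at most $j-i$, by [De2, 1.8.4].

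It follows that the weight filtration of the $\Gamma$-module $M_\ell$ has at most one splitting that is equivariant for some open subgroup of $\Gamma$. By (M1), each $s_x\otimes\mathbb Q_\ell$ is such a splitting. The identifications of stalks along étale paths preserve $\Lambda\otimes\mathbb Z_\ell$. So the $\ell$-part of $n(x)$ depends only on $z$. ∎

**Lemma 5.2.** *For each integer $n\geq1$, only finitely many $x\in\mathrm{WL}(M)$ satisfy $n(x)\mid n$.*

*Proof.* We may assume that $\mathrm{WL}(M)$ contains a point $x_0$. Then $G(x_0)$ is reductive. By (M2), so is $G_{x_0}/G_{x_0}^{\rm geo}$. Hence the monodromy group contains the unipotent radical of $G_{x_0}$. That radical is nontrivial and acts trivially on $\mathrm{gr}^WM$. So the weight filtration does not split on the underlying local system, nor on the variation of mixed Hodge structure.

Let $w$ be minimal such that the weight filtration of the variation $W_wM$ does not split. Then $W_{w-1}M$ is the sum of its graded pieces. For some $j<w$, pushing out along $W_{w-1}M\to\mathrm{gr}^W_jM$ gives a non-split extension of $\mathrm{gr}^W_wM$ by $\mathrm{gr}^W_jM$.

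Give this extension the image of the lattice $\Lambda\cap W_wM$. It defines a non-torsion admissible normal function $\nu$ for a pure variation of weight $j-w<0$. For $x\in\mathrm{WL}(M)$, the integral morphism $n(x)s_x$ shows that $n(x)\nu(x)=0$.

The zero locus of an admissible normal function of negative weight is algebraic [BP]. Since $n\nu\ne0$ and $X$ is a curve, the zero locus of $n\nu$ is finite. ∎

**Proof of Theorem A.** Let $E$ be the set of unlikely points of $\mathrm{WL}(M)$. By Theorem C, their reductions lie in the finite set $\bar{\mathcal X}(\bar{\mathbb F}_p)\smallsetminus U_\lambda$. By Lemma 5.1, the prime-to-$p$ part of $n(x)$ is bounded on $E$.

Repeat this with an embedding of a different residue characteristic. It follows that $n(x)$ is bounded on $E$. By Lemma 5.2, $E$ is finite.

Now suppose $\mathrm{WL}(M)$ is infinite. Then it contains a point $x$ that is not unlikely. Since $G(x)$ is reductive, it meets the unipotent radical of $G_x$ trivially. So $\mathfrak n_x$ embeds in $Q(x)$, and
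$$F^{-1}\mathfrak n_{x,\mathbb C}=\mathfrak n_{x,\mathbb C},\qquad\dim\mathrm{gr}_F^{-1}\mathfrak n_{x,\mathbb C}\le1.$$
The weights of $\mathfrak n$ are negative. By Hodge symmetry, its types lie among $(-1,0)$, $(0,-1)$ and $(-1,-1)$. Since $\mathfrak n\ne0$, we get $h^{-1,0}+h^{-1,-1}=1$. These are the two exceptional cases. ∎

**Proof of Corollary B.** (1) Put $V=R^{2c-1}f_*\mathbb Q(c)$. After removing finitely many points of $X$, the cohomology of the complement of the support of $Z$ gives an extension of motivic local systems
$$0\to V\to M\to\mathbb Q\to0,$$
whose Hodge realization is $\nu_Z$. Its stalk at $x$ is the Abel–Jacobi class of $Z_x$ in Nori motives. That class depends linearly on the class of $Z_x$ in $\mathrm{CH}^c(Y_x)_{\mathbb Q}$. This is the construction of [Jan, §9], applied to the realization of Voevodsky motives in the derived category of Nori motives [HMS, Ch. 10].

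Thus $M$ is not semisimple and $\mathrm{WL}(M)$ is infinite. Moreover $\mathfrak n\subset W_{-1}\mathrm{End}(M)=V$ has weight $-1$. By Theorem A, $\mathfrak n$ has rank two and type $\{(-1,0),(0,-1)\}$.

The unipotent radical acts trivially on $M/\mathfrak n$, so this quotient is semisimple. The extension therefore comes from an extension of $\mathbb Q$ by $\mathfrak n$, which proves (1).

(2) After a finite base change, the Ceresa cycles form a family. Their normal function takes values in the primitive summand of $(\Lambda^3H_1)(-1)$ [Ha1]. This summand is irreducible under $\mathrm{Sp}_{2g}$ and has rank at least $14$. Every rank two subvariation projects to zero in it. So (1) gives finiteness.

On the Torelli group, the monodromy of the Ceresa normal function is a nonzero multiple of the Johnson homomorphism [Ha1]. Both hypotheses therefore hold whenever $\pi_1(X)$ has finite index image in the mapping class group. For the smooth members of a general pencil of plane quartics, this map is surjective by the Zariski–Lefschetz theorem. ∎
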